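# A polylogarithmic approximation algorithm for minimum chordal completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Minimum Chordal Completion problem asks for a chordal supergraph of a given graph with as few edges as possible. Equivalently, it asks for the pivot order that gives the sparsest Cholesky factor of a matrix. Since the early 1990s, polylogarithmic approximation ratios have been known for graphs of bounded degree, while the ratio for general graphs has remained polynomial. We give an $O(\log^{3/2}n)$-approximation algorithm for all graphs. The same ordering approximates the operation count of Gaussian elimination within $O(\log^2 n)$. On graphs that exclude a fixed minor, both ratios are constant, and we also obtain a constant-factor approximation for Minimum Fill-in. Our main tool is an amortized way of keeping the boundaries of subproblems small, which was introduced for hub labeling on trees.

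## 1 Introduction

Direct solvers for sparse symmetric positive definite systems begin by choosing the order in which the variables are eliminated. Each elimination step may turn zero entries into nonzero ones, so this choice determines both the memory and the running time of the solver. The cost of an order depends only on the graph of the nonzero entries.

**Definition 1.1 (elimination ordering).** Let $G=(V,E)$ be a graph with $n$ vertices and $m$ edges, and let $\pi:V\to[n]$ be an ordering. Process the vertices in this order, each time turning the later neighbors of the current vertex into a clique. The resulting graph $G_\pi$ is the *filled graph*. We denote by $d_\pi(v)$ one plus the number of later neighbors of $v$ in $G_\pi$.

**Definition 1.2.** The *$\ell_p$-cost* of $\pi$ is $\|d_\pi\|_p=(\sum_v d_\pi(v)^p)^{1/p}$. Its *width* is $\|d_\pi\|_\infty=\max_v d_\pi(v)$.

The $\ell_1$-cost equals $n+|E(G_\pi)|$, the number of nonzero entries of the Cholesky factor. Every filled graph is chordal, and every chordal supergraph of $G$ contains a filled graph [RTL76]. Thus, minimizing the $\ell_1$-cost is the *Minimum Chordal Completion* problem. The *Minimum Fill-in* problem has the same optimal solutions, but counts only the added edges. The square of the $\ell_2$-cost is, up to a constant factor, the number of arithmetic operations of the factorization. The minimum width is $\mathrm{tw}(G)+1$, where $\mathrm{tw}$ denotes treewidth.

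Minimizing the $\ell_1$-cost or the $\ell_2$-cost is NP-hard [Yan81, LN14]. Gilbert [Gil88] showed that some nested dissection ordering is nearly optimal on graphs of bounded degree. Agrawal, Klein and Ravi [AKR93] gave the first approximation algorithms. For maximum degree $\Delta$, their ratio is
$$O\big(\min\{\sqrt\Delta\,\log^4 n,\ m^{1/4}\log^{3.5}n\}\big)$$
for Minimum Chordal Completion, and $O(\Delta\log^6 n)$ for the operation count. Better separator algorithms improve the logarithmic factors in these bounds, but not the polynomial ones. To our knowledge, it has been open since then whether a polylogarithmic ratio is possible for arbitrary degrees. For planar graphs, nested dissection gives ratio $O(\log n)$ for Minimum Chordal Completion [LRT79]. Polylogarithmic ratios are known for treewidth [FHL08] and treedepth (see [Ana26]), but these parameters control a maximum rather than a sum.

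For Minimum Fill-in with optimal value $k$, Natanzon, Shamir and Sharan [NSS00] obtained the ratios $8k$ and $O(\Delta^{2.5}\log^4(k\Delta))$. Fomin, Philip and Villanger [FPV15] obtained $O(\log k)$ on planar graphs and $O(\sqrt k\log k)$ on graphs that exclude a fixed minor.

**Our results.** We remove the dependence on the degree, and we do so for all $\ell_p$-costs with a single ordering.

**Theorem 1.3.** *There is a randomized polynomial-time algorithm that, given a graph $G$, returns an ordering $\pi$ such that, with high probability,*
$$\|d_\pi\|_p\le O\big((\log n)^{1/2+1/p}\big)\cdot\min_\sigma\|d_\sigma\|_p\qquad\text{for every }p\in[1,\infty].$$
*The hidden constant does not depend on $p$. If $G$ excludes a fixed minor, the factor is $O(1)$.*

After deleting isolated vertices we have $n\le 2m$. Hence Theorem 1.3 gives an $O(\log^{3/2}n)$-approximation for Minimum Chordal Completion. It also gives an $O(\log^2n)$-approximation for the operation count. A constant factor for all $p$ should not be expected on general graphs, since it is NP-hard to approximate treewidth within any constant [Bon26].

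Our second result concerns the number of added edges.

**Theorem 1.4.** *Minimum Fill-in has a randomized polynomial-time $O(\delta\log^{3/2}(k+1))$-approximation algorithm on graphs of degeneracy $\delta$, where $k$ is the optimal value. On graphs that exclude a fixed minor, the ratio is $O(1)$.*

**Our approach.** We start from an idea in the approximation scheme for hub labeling on trees of Angelidakis, Makarychev and Oparin [AMO17]; see Section 3.3 of Angelidakis's thesis [Ang18]. Their recursion allows only subproblems with a small boundary. When a boundary reaches the limit, they remove a balanced separator *of the boundary*, and they charge this step to the earlier steps that made the boundary grow. There, the size of the boundary governs the running time. In our problem it is the objective itself, and we apply the idea with a geometrically decreasing sequence of limits.

The idea is not sufficient on its own, because in a general graph a boundary may have no small balanced separator. In that case we leave the boundary intact and use a linear program to cut the subproblem into pieces, each adjacent to only a fraction of the boundary. The absence of a small separator is exactly what allows us to charge this linear program to the optimal ordering.

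Related amortized arguments appear in Frederickson's divisions of planar graphs [Fre87] and in the work of Gupta et al. on treewidth deletion [GLLMW19]. Lemma 3.2 is a version of the standard packing and covering argument for tree decompositions [RS86], and our linear program uses spreading constraints in the spirit of [ENRS00].

**Organization of material.** Section 2 contains definitions and a lower bound on the cost of an ordering. In Section 3 we show how to reduce the boundary and the width inside one subproblem. In Section 4 we deal with the boundary that a subproblem inherits from earlier rounds. We prove Theorem 1.3 in Section 5 and Theorem 1.4 in Section 6. We close with open problems in Section 7.

## 2 Preliminaries

### 2.1 Definitions

We identify connected components with their vertex sets. For $U\subseteq V$, the *boundary* $N(U)$ is the set of vertices outside $U$ that have a neighbor in $U$. Given an ordering $\pi$, let $T_\pi(v)$ be the component that contains $v$ in the subgraph induced by $\{u:\pi(u)\le\pi(v)\}$. We use the following standard facts (see [RTL76]).

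* The later neighbors of $v$ in $G_\pi$ form a clique, and they are exactly the vertices of $N(T_\pi(v))$. In particular, $d_\pi(v)=1+|N(T_\pi(v))|$.
* A connected set whose last vertex is $u$ is contained in $T_\pi(u)$.
* Restricting an ordering to an induced subgraph does not increase its width.
* A chordal graph has a tree decomposition whose bags are cliques. Hence every chordal supergraph of a graph $J$ has a clique with $\mathrm{tw}(J)+1$ vertices.

A set $S$ is a *$c$-balanced separator* of a vertex set $W$ in a graph $J$ if every component of $J-S$ contains at most $c|W|$ vertices of $W$.

### 2.2 Separators and random partitions

We use two known results as subroutines. Throughout, $\alpha,\beta\ge1$ are the parameters in these results for graphs with at most $n$ vertices.

**Theorem 2.1 (Feige, Hajiaghayi and Lee [FHL08]).** *For some $\alpha=O(\sqrt{\log n})$, there are randomized polynomial-time algorithms that, with high probability, do the following.*

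1. *Given a graph $J$, find a tree decomposition with bags of size at most $\alpha(\mathrm{tw}(J)+1)$, and hence an ordering of at most this width.*
2. *Given $J$ and $W$, find a $3/4$-balanced separator of $W$ whose size is at most $\alpha$ times the minimum size of a $2/3$-balanced separator of $W$.*

*If $J$ excludes a fixed minor, we can take $\alpha=O(1)$.*

**Theorem 2.2 ([Bar96, KPR93, FT03]).** *For some $\beta=O(\log n)$, the following holds. Given a graph with nonnegative edge lengths and a number $D>0$, we can sample in polynomial time a partition of the vertices into clusters such that:*

1. *any two vertices of a cluster are at distance at most $D$ in the graph;*
2. *for every vertex $v$ and every $r\ge0$, the ball of radius $r$ around $v$ meets more than one cluster with probability at most $\beta r/D$.*

*If the graph excludes a fixed minor, we can take $\beta=O(1)$.*

We make polynomially many calls to the algorithms of Theorem 2.1, and we assume from now on that all of them succeed.

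### 2.3 A lower bound on the cost of an ordering

For a chordal graph $H$ and a real number $s>0$, let $X(H,s)$ be the set of vertices that lie in a clique of $H$ with more than $s$ vertices. We will charge all our choices to sets of this form.

**Lemma 2.3.** *For every ordering $\sigma$ and every $s>0$,*
$$|X(G_\sigma,s)|\le 2\,|\{v:d_\sigma(v)>s/2\}|.$$

*Proof.* Let $X=X(G_\sigma,s)$, $j=\lfloor s/2\rfloor$ and $Q=\{v:d_\sigma(v)>j\}=\{v:d_\sigma(v)>s/2\}$. In any clique of $G_\sigma$, all vertices except possibly the last $j$ belong to $Q$.

We count the edges of $G_\sigma$ whose earlier endpoint is in $Q$ and whose later endpoint is in $X\setminus Q$. A vertex $u\in X\setminus Q$ lies in a clique with at least $2j+1$ vertices and is among the last $j$ of them. So $u$ has at least $j+1$ earlier neighbors in $Q$. On the other hand, the later neighbors of any vertex form a clique, so at most $j$ of them lie outside $Q$. Thus $(j+1)|X\setminus Q|\le j|Q|$, which gives $|X|\le2|Q|$. ∎

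In Sections 3 and 4, we fix a real number $t\ge1$ and an arbitrary chordal supergraph $H$ of $G$, and we write
$$X=X\big(H,\ t/(20\alpha)\big).$$
The algorithms know $t$, but $H$ and $X$ appear only in the analysis.

## 3 Reducing the boundary and the width of a subproblem

Let $J$ be an induced subgraph of $G$, given with an ordering $\tau$ of width at most $t$. In this section, boundaries and the sets $T(u)=T_\tau(u)$ are taken in $J$. Both of our lemmas use the following procedure, with different tests.

> **Algorithm 1: The sweep**
>
> Start with a given set of marked vertices. For every vertex $u$ of $J$, in the order $\tau$:
>
> 1. Let $L(u)$ be obtained from $T(u)$ by removing $T(z)$ for every vertex $z$ that has already been cut.
> 2. If $L(u)$ fails the test, then *cut* $u$, that is, mark all vertices of $\{u\}\cup N(T(u))$.

The sweep has three properties.

* **(S1)** A cut marks at most $t$ vertices, and none of them precedes the vertex being cut.
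* **(S2)** The sets $L(u)$ of distinct cut vertices are disjoint.
* **(S3)** Suppose that a cut vertex $z$ precedes $u$. Then every path from $u$ to $T(z)$ contains a marked vertex that comes after all vertices of $T(z)$.

The first two are immediate. For the third, note that $u\notin T(z)$, so the path meets $N(T(z))$.

Our first lemma carries out the amortized boundary reduction. It shows that any set of vertices can be postponed to the end of the ordering, at a constant-factor loss in width, if we are willing to double its size.

**Lemma 3.1.** *Given $R\subseteq V(J)$, we can find in polynomial time a set $R'\supseteq R$ with $|R'|\le2|R|$ and the following property. For every $\theta\ge0$, every component $D$ of*
$$J-\{y\in R':\tau(y)>\theta\}$$
*satisfies $|N(D)|\le 3t-1$.*

*Proof.* We run the sweep with $R$ initially marked, and we cut $u$ if $L(u)$ currently contains at least $2t$ marked vertices. Let $R'$ be the final set of marked vertices, and let $q$ be the number of cuts. By (S1) and (S2),
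$$2tq\le|R'|\le|R|+tq.$$
Hence $tq\le|R|$ and $|R'|\le2|R|$.

Let $u$ be the last vertex of $D$, so that $D\subseteq T(u)$. The vertices of $N(D)$ outside $T(u)$ lie in $N(T(u))$, so there are at most $t-1$ of them.

Now consider a vertex $y\in N(D)\cap T(u)$. It is marked, and $\theta<\tau(y)<\tau(u)$. Since $u\in D$, it follows that $u$ is unmarked, and so $u$ was not cut.

We claim that $y\in L(u)$. Otherwise, $y\in T(z)$ for a cut vertex $z$ that precedes $u$. Apply (S3) to a path from $u$ to $y$ inside $D\cup\{y\}$. We get a marked vertex $y'\in D$ with $\tau(y')>\tau(y)>\theta$, which contradicts the definition of $D$.

By (S1), $y$ was already marked when $u$ was processed. As $u$ was not cut, there are fewer than $2t$ such vertices $y$. ∎

**Lemma 3.2.** *We can find in polynomial time a set $R_1\subseteq V(J)$ with $|R_1|\le2\alpha|X\cap V(J)|$, together with an ordering of width at most $0.9t$ for every component of $J-R_1$.*

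*Proof.* We run the sweep with no vertex initially marked. We cut $u$ if the first algorithm of Theorem 2.1, applied to $J[L(u)]$, returns an ordering of width greater than $0.9t$. Let $R_1$ be the final set of marked vertices.

If $u$ is cut, then $\mathrm{tw}(J[L(u)])+1>0.9t/\alpha$. So $H[L(u)]$ has a clique with more than $0.9t/\alpha$ vertices, all of which lie in $X$. By (S2), there are at most $\alpha|X\cap V(J)|/(0.9t)$ cuts. The bound on $|R_1|$ follows from (S1).

Let $D$ be a component of $J-R_1$, with last vertex $u$. Then $u$ was not cut and $D\subseteq T(u)$. By (S3), $D$ avoids $T(z)$ for every cut vertex $z$ that precedes $u$. Hence $D\subseteq L(u)$, and we can restrict the ordering found for $J[L(u)]$ to $D$. ∎

## 4 Reducing the inherited boundary

Let $Y$ be the set of vertices chosen in earlier rounds. A vertex of $Y$ may be adjacent to many components of $G-Y$, so we cannot charge the work done in each component to its boundary separately. This is where large degrees cause difficulty. We prove the following.

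**Theorem 4.1.** *Suppose that every component $C$ of $G-Y$ satisfies $|N(C)|\le20t$. We can find in randomized polynomial time a set $R_2\subseteq V\setminus Y$ such that every component of $G-(Y\cup R_2)$ has at most $15t$ neighbors in $Y$ and, with high probability,*
$$|R_2|\le|Y|/50+72\beta|X|.$$

Call a connected set $C\subseteq V\setminus Y$ *heavy* if the set $W_C=N(C)\cap Y$ has more than $15t$ vertices. Since $C$ lies in a component of $G-Y$, we always have $|W_C|\le20t$. We first remove small balanced separators of the sets $W_C$ for as long as we can find them. We then handle the remaining heavy components with a linear program.

### 4.1 Splitting boundaries

**Lemma 4.2.** *We can find in polynomial time a set $Z_0\subseteq V\setminus Y$ with $|Z_0|\le|Y|/50$ and the following property. For every heavy component $C$ of $G-(Y\cup Z_0)$, the set $W_C$ has no $2/3$-balanced separator in $G$ of size at most $t/(20\alpha)$.*

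*Proof.* We maintain a collection of pairs $(U,M)$ with $M\subseteq U$. The sets $U\setminus M$ partition $V\setminus(Y\cup Z_0)$, and every pair satisfies $N(U\setminus M)\subseteq M$. Initially $Z_0=\emptyset$, and the only pair is $(V,Y)$.

For each pair $(U,M)$ and each heavy component $C$ of $G[U\setminus M]$, we run the second algorithm of Theorem 2.1 on $G[U]$ and $W_C\subseteq M$. Suppose that it returns a separator $S$ with $|S|\le t/20$.

We divide the components of $G[U]-S$ into two groups, with vertex sets $A_1$ and $A_2$, so that each group contains at most $\frac34|W_C|$ vertices of $W_C$. To do so, we add components to $A_1$ in decreasing order of their intersections with $W_C$, until $A_1$ contains a quarter of $W_C$ or no component is left. We then replace $(U,M)$ by the two pairs
$$\big(A_j\cup S,\ (M\cap A_j)\cup S\big),\qquad j=1,2,$$
and we add $S\setminus Y$ to $Z_0$. The invariants are preserved. We repeat this until no such split is found.

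Each new pair has at least $3t$ vertices in its second set, because
$$|A_j\cap W_C|\ge|W_C|/4-t/20>3t.$$
A split increases the sum of $|M|$ over all pairs by at most $2|S|\le t/10$. So after $q\ge1$ splits,
$$3t(q+1)\le|Y|+qt/10.$$
Thus $q\le|Y|/(2.9t)$. The process therefore stops after polynomially many steps, and $|Z_0|\le qt/20\le|Y|/50$.

By the invariants, a heavy component $C$ of $G-(Y\cup Z_0)$ is a component of $G[U\setminus M]$ for some final pair. Suppose that $W_C$ had a $2/3$-balanced separator in $G$ of size at most $t/(20\alpha)$. Its intersection with $U$ would be such a separator in $G[U]$, and we would have performed another split. ∎

### 4.2 A linear programming relaxation

Fix a heavy component $C$ of $G-(Y\cup Z_0)$, and write $W=W_C$. We want to delete few vertices of $C$ so that every remaining component is adjacent to at most a $2/3$ fraction of $W$. In the relaxation below, $x_v$ indicates that $v$ is deleted, and $y_{vw}$ indicates that the component of $v$ is adjacent to $w$. Let $\mathcal P_{vw}$ be the set of paths in $G[C]$ from $v$ to a neighbor of $w$.

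$$\begin{aligned}
(\mathbf{LP}_C)\qquad\min:\quad&\sum_{v\in C}x_v\\
\text{s.t.:}\quad&y_{vw}+\sum_{u\in P}x_u\ge1&&\forall v\in C,\ w\in W,\ P\in\mathcal P_{vw},\\
&\sum_{w\in W}y_{vw}\le\tfrac23|W|&&\forall v\in C,\\
&x,y\ge0.
\end{aligned}$$

Shortest path computations give a separation oracle, so we can solve $\mathbf{LP}_C$ in polynomial time. We denote its optimal value by $OPT_C$.

**Lemma 4.3.** $OPT_C\le|X\cap C|$.

*Proof.* It suffices to show that every component $D$ of $G[C\setminus X]$ has at most $\frac23|W|$ neighbors in $W$. Then deleting $X\cap C$ gives a feasible integral solution.

Suppose that $W'=N(D)\cap W$ has more than $\frac23|W|$ vertices. Take a tree decomposition of $H$ whose bags are cliques; it is also a tree decomposition of $G$. Since $D$ is connected, the nodes whose bags meet $D$ form a subtree $\mathcal T$. Since $D$ avoids $X$, each of these bags has size at most $t/(20\alpha)$.

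Every $w\in W'$ has a neighbor in $D$, so we can assign $w$ to a node of $\mathcal T$ whose bag contains it. Choose a node $a$ of $\mathcal T$ such that each component of $\mathcal T-a$ is assigned at most $|W'|/2$ vertices, and let $S$ be the bag of $a$.

The bags that meet a given component of $G-S$ all lie in one branch of the decomposition tree at $a$. So this component contains at most $|W'|/2$ vertices of $W'$, and hence at most
$$|W|-|W'|/2<\tfrac23|W|$$
vertices of $W$. Thus $S$ is a $2/3$-balanced separator of $W$ in $G$ of size at most $t/(20\alpha)$. This contradicts Lemma 4.2. ∎

**Lemma 4.4.** *We can find in randomized polynomial time a set $Z_C\subseteq C$ such that every component of $G[C\setminus Z_C]$ has at most $\frac34|W|$ neighbors in $W$ and, with high probability, $|Z_C|\le72\beta\cdot OPT_C$.*

*Proof.* Let $(x,y)$ be an optimal solution of $\mathbf{LP}_C$. Give each edge $uv$ of $G[C]$ length $\max\{x_u,x_v\}$, and sample a partition as in Theorem 2.2 with diameter bound $1/18$. Put $v$ in $Z_C$ if $x_v>1/18$, or if the ball of radius $x_v$ around $v$ meets more than one cluster. Then
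$$\mathbb E|Z_C|\le(18+18\beta)\,OPT_C\le36\beta\cdot OPT_C.$$
We keep the smallest of $O(\log n)$ independent samples. By Markov's inequality, it satisfies the claimed bound with high probability.

Let $u,v\notin Z_C$ be adjacent, with $x_u\le x_v$. Then $u$ lies in the ball of radius $x_v$ around $v$, so $u$ and $v$ are in the same cluster. Hence every component $D$ of $G[C\setminus Z_C]$ lies in a single cluster.

Fix $v\in D$, and let $w\in W$ have a neighbor in $D$. There is a path $P$ in $G[C]$ from $v$ to this neighbor with total edge length at most $1/18$. For every vertex $u\ne v$ of $P$, the value $x_u$ is at most the length of the edge that enters $u$. So
$$\sum_{u\in P}x_u\le x_v+1/18\le1/9,$$
and therefore $y_{vw}\ge8/9$. The number of such vertices $w$ is at most $\frac98\cdot\frac23|W|=\frac34|W|$. ∎

*Proof of Theorem 4.1.* Let $R_2$ be the union of $Z_0$ and the sets $Z_C$, over all heavy components $C$ of $G-(Y\cup Z_0)$. Since $\frac34|W_C|\le15t$, no heavy component remains. The components $C$ are disjoint, so Lemmas 4.2, 4.3 and 4.4 give $|R_2|\le|Y|/50+72\beta|X|$. ∎

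## 5 An $O(\log^{3/2}n)$-approximation algorithm

The algorithm builds the ordering from its end. It maintains a set $Y_i$ of vertices that will be eliminated last, together with an ordering of each component of $G-Y_i$.

> **Algorithm 2: An ordering for all $\ell_p$-costs**
>
> 1. Set $Y_0=\emptyset$, and let $t_i=0.9^i\,n$. Give every component of $G$ an arbitrary ordering.
> 2. For $i=0,1,\dots$, as long as $t_i\ge1$, do the following with $t=t_i$.
>    * (a) Apply Lemma 3.2 to every component of $G-Y_i$. Let $R_1$ be the union of the resulting sets.
>    * (b) Apply Theorem 4.1 with $Y=Y_i$ to get $R_2$.
>    * (c) Apply Lemma 3.1 to every component $C$ of $G-Y_i$, with its current ordering and $R=(R_1\cup R_2)\cap C$. Let $R'$ be the union of the resulting sets.
>    * (d) Set $Y_{i+1}=Y_i\cup R'$. Order each component of $G-Y_{i+1}$ by restricting the ordering found in (a).
> 3. Return an ordering $\pi$ that places $Y_{i+1}\setminus Y_i$ before $Y_i$ for every $i$. Within each component of $G-Y_i$, the vertices of $Y_{i+1}\setminus Y_i$ follow the ordering used in step (c) of round $i$.

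**Claim 5.1.** *For every $i$, each component $C$ of $G-Y_i$ has an ordering of width at most $t_i$ and satisfies $|N(C)|\le20t_i$.*

*Proof.* This is clear for $i=0$. Assume that it holds for $i$, and let $D$ be a component of $G-Y_{i+1}$. By Lemma 3.2, the ordering of $D$ has width at most $0.9t_i=t_{i+1}$. By Theorem 4.1, $D$ has at most $15t_i$ neighbors in $Y_i$. By Lemma 3.1 with $\theta=0$, it has at most $3t_i$ neighbors in $R'$. The total is at most $18t_i=20t_{i+1}$. ∎

So every step of the algorithm is applicable. Let $I=O(\log n)$ be the first index with $t_I<1$. A nonempty graph has no ordering of width less than $1$, so $Y_I=V$ and $\pi$ orders all the vertices.

**Claim 5.2.** *If $v\in Y_{i+1}\setminus Y_i$, then $d_\pi(v)\le23t_i$.*

*Proof.* Let $C$ be the component of $G-Y_i$ that contains $v$, and let $\tau$ be its ordering in step (c). Then $T_\pi(v)$ is a component of $G[C]-\{y\in R'\cap C:\tau(y)>\tau(v)\}$. By Lemma 3.1, it has at most $3t_i-1$ neighbors in $C$. By Claim 5.1, it has at most $20t_i$ neighbors outside $C$. ∎

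*Proof of Theorem 1.3.* We condition on the event that all subroutines meet their guarantees. This event does not depend on $H$, since Lemma 4.4 compares its output with the value of the linear program.

Fix an ordering $\sigma$ and a finite $p\ge1$. Take $H=G_\sigma$, and let $X_i=X(H,t_i/(20\alpha))$ and $\gamma=4\alpha+144\beta$. Lemmas 3.1 and 3.2 and Theorem 4.1 give
$$|Y_{i+1}|\le|Y_i|+2(|R_1|+|R_2|)\le1.04\,|Y_i|+\gamma|X_i|.\tag{1}$$

Let $\Phi=\sum_{i<I}t_i^p|Y_{i+1}|$. Since $Y_0=\emptyset$ and $t_i^p\le0.9\,t_{i-1}^p$, we have $\sum_{i<I}t_i^p|Y_i|\le0.9\,\Phi$. Multiplying (1) by $t_i^p$ and summing over $i$, we get
$$\Phi\le0.936\,\Phi+\gamma\sum_{i<I}t_i^p|X_i|,\qquad\text{and so}\qquad\Phi\le16\gamma\sum_{i<I}t_i^p|X_i|.$$

By Lemma 2.3 and the formula for a geometric series,
$$\sum_{i<I}t_i^p|X_i|\le2\sum_{v\in V}\ \sum_{i:\,t_i<40\alpha d_\sigma(v)}t_i^p\le20\,(40\alpha)^p\,\|d_\sigma\|_p^p.$$

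Claim 5.2 gives $\|d_\pi\|_p\le23\,\Phi^{1/p}$. Putting these bounds together,
$$\|d_\pi\|_p\le920\,\alpha\,(320\gamma)^{1/p}\,\|d_\sigma\|_p.$$
The case $p=\infty$ follows by taking the limit.

In general graphs, $\alpha=O(\sqrt{\log n})$ and $\gamma=O(\log n)$. All subroutines run on subgraphs of $G$, so both parameters are constant when $G$ excludes a fixed minor. ∎

## 6 Minimum Fill-in on sparse graphs

We now prove Theorem 1.4. We reduce the instance to a minor of $G$ with $O(k)$ vertices, for which we can afford to pay for the existing edges. The reduction builds on the vertex partitions of Kaplan, Shamir and Tarjan [KST99] and of [NSS00, FPV15], and on the chordality criterion of Lekkerkerker and Boland [LB62].

A *hole* is an induced cycle of length at least four. We call $(x,b,y)$ a *hole triple* if these vertices are consecutive on a hole. Writing $N[b]=N(b)\cup\{b\}$, this holds exactly when $x$ and $y$ are non-adjacent and both lie in $N(C)$ for some component $C$ of $G-N[b]$. So we can list all hole triples in polynomial time. Moreover, $b$ lies on no hole if and only if all these sets $N(C)$ are cliques.

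A *triangulation* of a graph is a set of edges whose addition makes it chordal. Let $F^*$ be a minimum triangulation of $G$, with $|F^*|=k$, and let $V^*$ be the set of its endpoints.

**Claim 6.1.** *If $(x,b,y)$ is a hole triple, then $b\in V^*$ or $xy\in F^*$. In particular, every edge of a hole has an endpoint in $V^*$.*

*Proof.* Suppose that neither holds. In $G+F^*$, take a shortest path from $x$ to $y$ that uses only vertices of the hole other than $b$. Together with $b$, it forms a hole of $G+F^*$, which is a contradiction. ∎

> **Algorithm 3: Minimum Fill-in on sparse graphs**
>
> 1. Find a maximal matching among the edges that lie on holes. Let $A_0$ be its vertex set.
> 2. Form a bipartite graph in which a vertex $b\notin A_0$ is joined to a pair $xy$ whenever $(x,b,y)$ is a hole triple. Find a minimum vertex cover of it, consisting of a set $A_1$ of vertices and a set $P$ of pairs.
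> 3. Let $A=A_0\cup A_1$ and $J=G[A]+P$. Run Algorithm 2 on $J$, and discard fill edges until an inclusion-minimal triangulation $F$ of $J$ remains.
> 4. Return $P\cup F$.

Every edge of a hole has an endpoint in $A_0$. So all pairs in $P$ lie inside $A_0$, and $J$ is well defined. Step 3 takes polynomial time, because a triangulation that is not minimal has a single removable edge [RTL76]. By König's theorem, each pair $xy\in P$ has a *partner* $b\notin A$ such that $(x,b,y)$ is a hole triple, and these partners are distinct.

**Lemma 6.2.** *The graph $J$ is a minor of $G$ with at most $7k$ vertices, and it has a chordal supergraph with at most $(7\delta+1)k$ edges.*

*Proof.* By Claim 6.1, the matching in step 1 has at most $|V^*|\le2k$ edges, so $|A_0|\le4k$. By the same claim, $V^*$ and $F^*$ together cover the bipartite graph of step 2, so $|A_1|+|P|\le3k$.

Let $A^+$ consist of $A$ and the partners, so that $|A^+|\le7k$. In $G[A^+]$, contract the partner of each pair $xy$ into $x$. The result contains $J$.

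The graph $(G+F^*)[A^+]$ is chordal and has at most $7\delta k+k$ edges. The same contractions turn it into a supergraph of $J$ on $A$, and contractions preserve chordality. ∎

**Lemma 6.3.** *The graph $G+P+F$ is chordal.*

*Proof.* We first show that no vertex $b\notin A$ lies on a hole of $G^+=G+P$. The neighborhood of $b$ is the same in $G$ and $G^+$. Let $C$ be a component of $G-N[b]$. Every non-adjacent pair in $N(C)$ forms a hole triple with $b$, and so belongs to $P$. Thus $N(C)$ is a clique of $G^+$.

It remains to check that no pair $xy\in P$ has $x\in C$ and $y\notin C\cup N(C)$. Suppose that one does. Let $b'$ be its partner, and take a hole of $G$ on which $x,b',y$ are consecutive. Both arcs of this hole between $x$ and $y$ have an interior vertex in $N(C)$. So $N(C)$ contains $b'$ and a vertex $z$ that is not adjacent to $b'$. Then $(b',b,z)$ is a hole triple. This is impossible, since the edge $b'b$ has no endpoint in $A_0$.

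Hence the components of $G^+-N[b]$ and their boundaries are the same as in $G$. These boundaries are cliques, so $b$ lies on no hole of $G^+$.

Next, we start from $U=A$ and add the remaining vertices one at a time. We maintain that $F$ is a minimal triangulation of $G^+[U]$, which is true initially. Let $b$ be the next vertex, and let $K=G^+[U\cup\{b\}]$. Since $b$ lies on no hole of $K$, every component $C$ of $K-N_K[b]$ has a clique $N_K(C)$ as its boundary.

No edge of $F$ joins $C$ to a vertex outside $C\cup N_K(C)$. Indeed, deleting all such edges from $G^+[U]+F$ leaves two chordal graphs glued along the clique $N_K(C)$. Such a graph is chordal, so by minimality there were no edges to delete.

It follows that $b$ lies on no hole of $K+F$. Since $(K+F)-b$ is chordal, so is $K+F$. Finally, $F$ is minimal for $K$, because it is minimal for the induced subgraph $K-b$. ∎

*Proof of Theorem 1.4.* By Lemma 6.3, the output is a triangulation of $G$. Its size is at most the number of edges of $J+F$. By Theorem 1.3 and Lemma 6.2, this is $O(\log^{3/2}(k+1))\cdot(7\delta+1)k$. If $G$ excludes a fixed minor, then so does $J$, and $\delta$ is bounded by a constant. In that case the bound is $O(k)$. ∎

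## 7 Open problems

1. Does Minimum Fill-in have a polylogarithmic approximation on all graphs? Our results do not give one for dense graphs that are almost chordal, where the number of added edges can be far smaller than $m$.
2. Can the ratio for Minimum Chordal Completion be improved to $O(\log n)$? Our bound is $O(\alpha(\alpha+\beta))$, and it would suffice to avoid multiplying the separator loss $\alpha$ by the rounding loss $\beta$.
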